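# Monoidal categorification and quantum positivity beyond symmetric type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that quiver Hecke algebras of every symmetrizable Kac–Moody type, over any field and with any parameters, give monoidal categorifications of the quantum unipotent coordinate rings. This yields quantum Laurent positivity for the cluster algebras of all positive braids. By a separate argument, we prove quantum Laurent positivity and positivity of quantum theta functions for every exchange matrix whose symmetrizer consists of powers of one prime.

## 1. Introduction

Put $v=q^{1/2}$, $\mathbb A=\mathbb Z[v^{\pm1}]$ and $\mathbb A_+=\mathbb N[v^{\pm1}]$. Let $C$ be a symmetrizable generalized Cartan matrix, $w$ an element of its Weyl group, and $R$ a quiver Hecke algebra of type $C$ over a field $\mathbf k$. The quantum cluster algebra $A_q(\mathfrak n(w))$ is the Grothendieck ring of a monoidal category $\mathscr C_w$ of graded $R$-modules. A simple module $L$ is *real* if $L\circ L$ is simple, and *prime* if it is not a nontrivial convolution product.

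**Theorem A.** *For all $C$, $w$, $\mathbf k$ and all parameters of $R$, the category $\mathscr C_w$ is a monoidal categorification of $A_q(\mathfrak n(w))$. More precisely:*

1. *Every quantum cluster monomial is, up to a power of $v$, the class of a real simple module. Cluster variables correspond to prime modules.*
2. *If $\mathbf k$ is algebraically closed, all these modules admit affinizations.*
3. *If $M_k,M_k'$ is an exchange pair, then $M_k\circ M_k'$ and $M_k'\circ M_k$ are nonsplit extensions, in opposite orders, of the simple modules corresponding to the two exchange monomials, up to grading shifts.*

Call a skew-symmetrizable matrix $B$ *quantum positive* if, in every quantum cluster algebra with principal part $B$, every cluster variable has Laurent coefficients in $\mathbb A_+$ in every seed. The quantum positivity conjecture says that every $B$ has this property.

**Theorem B.** *For any word $\mathbf i$ in any symmetrizable Cartan matrix, the principal part of the exchange matrix $B^{\mathbf i}$ is quantum positive. So is every matrix obtained from it by mutations and passage to principal submatrices. This includes all mutation-acyclic matrices.*

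**Theorem C.** *Suppose $B$ has a symmetrizer $\operatorname{diag}(\delta_k)$ whose ratios $\delta_j/\delta_k$ are integer powers of one prime. Then $B$ is quantum positive. For quantum seeds with this symmetrizer, all quantum theta functions have expansion coefficients and structure constants in $\mathbb A_+$.*

Theorem C places no restriction on rank or mutation class. It covers the symmetrizers of all irreducible finite and affine root systems.

### Previous results

Monoidal categorification was introduced by Hernandez and Leclerc [HL]. Kang, Kashiwara, Kim and Oh [KKKO] proved Theorem A for symmetric quiver Hecke algebras.

In general type, Goodearl and Yakimov [GY] constructed the cluster structure. Qin [Qin] and McNamara [McN] showed that cluster monomials are dual canonical. This gives neither simplicity nor positivity, since in non-symmetric type the dual canonical basis generally differs from the basis of simple modules. Simplicity was known for the seeds of reduced words [KKOP1, KKOP2] and of $\mathbf i$-boxes [KK]; the last paper records the general statement as unproved. Jung and Oh [JO] constructed folding homomorphisms, showed that they fold the $\mathbf i$-box seeds, and asked for a realization through quiver Hecke algebras. Their paper is our starting point.

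Classical positivity is proved in [LS, GHKK]. In the skew-symmetric case, quantum positivity is due to Davison [Dav], and positivity of theta functions to Davison and Mandel [DMa]. Beyond that case, there are results for special seeds [KKOP2, LO]. Tang [T1] proved the rank-two greedy positivity conjecture of [LLRZ]. Tang [T2] also deduced positivity in rank three from a mutation-acyclic theorem, which is announced there but described as not yet public. Theorem B contains that theorem.

We do not prove quantum positivity for every skew-symmetrizable matrix. The theta function statement of Theorem C does need a hypothesis: it already fails in rank two for the symmetrizer $(2,3)$; see [LLRZ, DMa, N2].

### Method

In Section 3 we use the twist automorphism to show that *every* seed unfolds. In Section 4 we use Webster's unfurling [Web] to turn the unfolded modules into $R$-modules, and in Section 5 the Laurent phenomenon forces them to be simple. Section 6 is independent of Sections 3–5 and proves Theorem C.

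## 2. Conventions and quoted results

### Cluster algebras

We follow [BZ]. A quantum seed has indices $J\supset J_{\rm ex}$, an exchange matrix $\tilde B$ with columns $b_k$, and a skew form $\Lambda$ with $\tilde B^T\Lambda=(\operatorname{diag}(\delta_k)\ \ 0)$, where $\delta_k>0$. With $[a]_+=\max(a,0)$,
$$X^mX^{m'}=v^{\Lambda(m,m')}X^{m+m'},\qquad X_k'=X^{-e_k+[b_k]_+}+X^{-e_k+[-b_k]_+}.$$
Frozen variables are not inverted. Put $Y_k=X^{b_k}$, and write $x_k,y_k$ for the specializations at $v=1$. The $y_k$ are algebraically independent. Mutation at $j$ acts on them by [FZ]
$$y_j'=y_j^{-1},\qquad y_i'=y_i\,y_j^{[b_{ji}]_+}(1+y_j)^{-b_{ji}}\quad(i\ne j).\tag{1}$$
An element has *degree $g$* in a seed if it equals $x^gF(y)$ for a polynomial $F$ with $F(0)=1$.

Let $C=(c_{ij})_{i,j\in I}$ and $(\alpha_i,\alpha_j)=d_ic_{ij}$. For a word $\mathbf i=(i_1,\dots,i_l)$, let $k_+$ be the next position carrying the letter $i_k$, or $\infty$ if there is none. Position $k$ is mutable if $k_+<\infty$. The nonzero entries of $B^{\mathbf i}$ are
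$$b_{jk}=\begin{cases}1&k=j_+,\\-1&j=k_+,\\c_{i_ji_k}&j<k<j_+<k_+,\\-c_{i_ji_k}&k<j<k_+<j_+.\end{cases}$$
Let $\mathcal A(\mathbf i)$ be the corresponding commutative cluster algebra.

### Folding

An *unfolding* of $C$ is a simply-laced Cartan matrix $\hat C$ with a finite group of diagram automorphisms, whose orbits $I_i$ ($i\in I$) contain no edges and satisfy $c_{ij}=\sum_{a\in I_i}\hat c_{ab}$ for $b\in I_j$. Replacing each letter $i$ by the letters of $I_i$ gives a word $\hat{\mathbf i}$. Write $\bar a$ for the position of $\mathbf i$ below a position $a$ of $\hat{\mathbf i}$.

Say that an exchange matrix $(\hat b_{ca})$ *unfolds* $(b_{jk})$ if, for every mutable $a$ and every $j$, the entries $\hat b_{ca}$ with $\bar c=j$ have the same weak sign and sum to $b_{j\bar a}$. We use two results of Jung and Oh.

**(F1)** [JO, 2.5, 3.8, 3.10, 6.4] The matrix $B^{\hat{\mathbf i}}$ unfolds $B^{\mathbf i}$. There is an algebra homomorphism $\phi:\mathcal A(\hat{\mathbf i})\to\mathcal A(\mathbf i)$ with $\phi(\hat x_a)=x_{\bar a}$ on the initial seed. If $\mathbf i$ is reduced, so is $\hat{\mathbf i}$.

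**(F2)** [JO, 10.6, 10.7, 10.13] After inverting the frozen variables, $\mathcal A(\mathbf i)$ has a twist automorphism $\tau$. It sends cluster variables to cluster monomials times frozen Laurent monomials. In every seed, $\tau(x_k)$ has degree $-e_k$. The twist $\hat\tau$ of $\mathcal A(\hat{\mathbf i})$ satisfies $\phi\hat\tau=\tau\phi$.

### Quiver Hecke algebras

The parameters are polynomials $Q_{ij}(s,s')=Q_{ji}(s',s)$ for $i\ne j$. They are homogeneous of degree $-d_ic_{ij}$ when $s,s'$ have degrees $d_i,d_j$, and the coefficient of $s^{-c_{ij}}$ is invertible.

The algebra $R(\beta)$ is generated by idempotents $e(\nu)$, indexed by words $\nu$ of weight $\beta$, by dots $\xi_k$, and by crossings $\psi_k$. The degrees of $\xi_ke(\nu)$ and $\psi_ke(\nu)$ are $2d_{\nu_k}$ and $-(\alpha_{\nu_k},\alpha_{\nu_{k+1}})$. There are finitely many relations, with coefficients polynomial in the parameters, and $R(\beta)$ is a finite module over the polynomial ring in the dots.

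Order $I$, and let $\sigma_k$ exchange places $k$ and $k+1$. Then $R(\beta)$ acts faithfully on $\bigoplus_\nu\mathbf k[\xi]e(\nu)$ by [KL, Rou]
$$\psi_ke(\nu)=\begin{cases}(\xi_k-\xi_{k+1})^{-1}(\sigma_k-1)&\nu_k=\nu_{k+1},\\ \sigma_k&\nu_k<\nu_{k+1},\\ \sigma_k\,Q_{\nu_k\nu_{k+1}}(\xi_k,\xi_{k+1})&\nu_k>\nu_{k+1}.\end{cases}\tag{2}$$

We use the following facts about finite-dimensional graded modules.

**(K1)** [KL, Rou] Simple modules are absolutely simple. At $v=1$, the Grothendieck ring embeds in the graded dual of $U(\mathfrak n)$. The class $[M]_1$ is the functional $e_\nu\mapsto\dim e(\nu)M$, where $e_\nu=e_{\nu_n}\cdots e_{\nu_1}$ is a product of Chevalley generators.

**(K2)** [GY, KKOP1, KKOP2] Let $\mathbf i$ be a reduced word for $w$. The Grothendieck ring of the Serre subcategory $\mathscr C_w$, extended to $\mathbb A$, is a quantum cluster algebra with initial matrix $B^{\mathbf i}$. Up to powers of $v$, the initial variables are the minors $D(s_{i_1}\cdots s_{i_k}\varpi_{i_k},\varpi_{i_k})$, and all monomials in them are classes of simple modules.

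**(K3)** [KKKO] Theorem A(1) holds over $\mathbb C$ if every $Q_{ij}$ is a polynomial in $s-s'$.

**(K4)** [KP, §2] An *affinization* (of degree 2) of a simple module $L$ is a graded $R(\beta)[z]$-module $\mathsf M$, with $\deg z=2$, such that:

- $\mathsf M$ is finite free over $\mathbf k[z]$, and $\mathsf M/z\mathsf M\cong L$;
- no element $\sum_\nu\big(\prod_{\nu_k=i}\xi_k\big)e(\nu)$, for $i\in I$, annihilates $\mathsf M$.

If $L$ is real and has an affinization, and $N$ is simple, then $L\circ N$ and $N\circ L$ have simple heads and socles. Up to shift, the head of each is the socle of the other.

## 3. Every seed unfolds

The twist detects the negative entries of an exchange matrix before any cancellation caused by folding.

**Lemma 1.** *Fix a seed and a mutable index $k$, and write $x_k\tau(x_k)=F_k(y)$. Then $F_k$ has nonnegative coefficients. For every mutable $j$, the coefficient of $y_ky_j$ in $F_k$ is $[-b_{jk}]_+$.*

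*Proof.* Nonnegativity follows from (F2) and classical positivity.

First mutate at $k$. We have $x_k^{-1}(1+y_k)=x_k'\prod_ix_i^{-[-b_{ik}]_+}$. By the mutation rule for $g$-vectors [FZ, GHKK], the exponent of this monomial is the degree of $\tau(x_k)$ in the new seed. So $F_k/(1+y_k)$ is a polynomial in $y'$. Let $G(y_k)$ be the part of $F_k$ involving no other variable. By (1), $G(y_k)/(1+y_k)$ is a polynomial in $y_k^{-1}$. Since $G(0)=1$, this forces $G=1+y_k$. This proves the case $j=k$, and shows that $y_k$ has coefficient $1$.

Now mutate at $j\ne k$. The variable $x_k$ is unchanged, so $F_k$ is again a polynomial in $y'$ by (F2). Let $y_kP(y_j)$ be the part of $F_k$ that is linear in $y_k$ and involves no variable other than $y_k,y_j$. Put $b=b_{jk}$. By (1),
$$P(y)=y^{[b]_+}(1+y)^{-b}P'(y^{-1})$$
for a polynomial $P'$. Hence $\deg P\le[-b]_+$, and $(1+y)^{[-b]_+}$ divides $P$. As $P(0)=1$, we get $P=(1+y)^{[-b]_+}$. ∎

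**Proposition 2.** *Fix an unfolding of $C$ and a word $\mathbf i$. Lift any mutation sequence by replacing $\mu_k$ with $\prod_{\bar a=k}\mu_a$. Then the resulting upstairs matrix unfolds the downstairs matrix, and the resulting cluster variables satisfy $\phi(\hat x_a)=x_{\bar a}$. In particular, every cluster monomial of $\mathcal A(\mathbf i)$ is the image of a cluster monomial of $\mathcal A(\hat{\mathbf i})$.*

For adaptable reduced words this goes back to Demonet [Dem]; see also [McN].

*Proof.* We induct on the length of the sequence, simultaneously for all words. Length zero is (F1).

Suppose the assertions hold for a pair of seeds, and mutate at $k$. Since $b_{kk}=0$, there are no arrows inside the fibre over $k$, so the lifted mutations commute. The unfolding property gives
$$\sum_{\bar c=j}[\pm\hat b_{ca}]_+=[\pm b_{j\bar a}]_+.\tag{3}$$
Thus $\phi$ sends each lifted exchange relation to the exchange relation at $k$, and the new variables correspond under $\phi$.

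Entries in a row or column over $k$ change sign. The other entries become
$$\hat b_{ca}+\sum_{\bar s=k}\big([\hat b_{cs}]_+[\hat b_{sa}]_+-[-\hat b_{cs}]_+[-\hat b_{sa}]_+\big).$$
Summing over $\bar c=j$ and using (3) shows that the new matrices satisfy the sum condition.

It remains to prove the sign condition. From now on all symbols refer to the new seeds. The sum condition gives $\phi(\hat y_c)=y_{\bar c}$. By (F2), the substitution $\hat y_c\mapsto y_{\bar c}$ therefore sends $\hat F_a$ to $F_{\bar a}$. For mutable $j$, Lemma 1 now gives
$$\Big[-\sum_{\bar c=j}\hat b_{ca}\Big]_+=[-b_{j\bar a}]_+\ \ge\ \sum_{\bar c=j}[-\hat b_{ca}]_+ .$$
This is impossible if both signs occur among these $\hat b_{ca}$.

For frozen $j$, append one copy of every letter of $I$ to $\mathbf i$. All old positions become mutable, and $B^{\mathbf i}$, $B^{\hat{\mathbf i}}$ are submatrices of the new matrices. They remain submatrices along our mutation sequence. The case just proved, applied to the longer word, gives the sign condition in row $j$. ∎

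## 4. Every cluster monomial is the class of a module

Fix a reduced word $\mathbf i$ for $w$ and a cluster monomial $u\in\mathcal A(\mathbf i)\subset U(\mathfrak n)^*$ of weight $\beta$.

**Proposition 3.** *Let $\mathbf k$ be algebraically closed and let the parameters be arbitrary. There is a finite-dimensional ungraded $R(\beta)$-module $M$ on which the dots are invertible, such that $\dim e(\nu)M=u(e_\nu)$ for all $\nu$.*

*Proof.* Over an algebraically closed field, homogeneity gives a factorization
$$Q_{ij}(s,s')=\kappa\prod_{r=1}^{g}\big(s^{-c_{ij}/g}-\lambda_r\,s'^{\,-c_{ji}/g}\big),\qquad g=\gcd(c_{ij},c_{ji}),\tag{4}$$
with $\kappa,\lambda_r\ne0$. The product is empty if $c_{ij}=0$. Call parameters over $\mathbb C$ *cyclotomic* if, for each pair $i\neq j$, the $\lambda_r$ are distinct roots of unity. Steps 1–3 treat this case.

**Step 1: an unfolding adapted to $Q$.** Let $\mathbb U_m$ be the group of $m$-th roots of unity. Choose a multiple $N$ of all the $d_i$ such that the roots of every $Q_{ij}(s,1)$ lie in $\mathbb U_{N/d_i}$. Put
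$$\hat I=\{(i,a):i\in I,\ a\in\mathbb U_{N/d_i}\}.$$
Join $(i,a)$ to $(j,b)$ when $i\ne j$ and $Q_{ij}(a,b)=0$. By homogeneity, $\zeta\cdot(i,a)=(i,\zeta^{d_i}a)$ defines an action of $\mathbb U_N$ on this graph, and its orbits are the fibres over $I$. Each $Q_{ij}(s,b)$ has $-c_{ij}$ simple roots, all in $\mathbb U_{N/d_i}$. So the graph defines an unfolding $\hat C$ of $C$.

Order $\hat I$ compatibly with $I$. Let $\hat R$ be its quiver Hecke algebra over $\mathbb C$, with $\hat Q_{\imath\jmath}=(s-s')^{-\hat c_{\imath\jmath}}$ for $\imath>\jmath$.

**Step 2: a module over $\hat R$.** The elements $\sum_ae_{(i,a)}$ and $\sum_af_{(i,a)}$ satisfy the Chevalley–Serre relations for $C$. Restriction therefore gives an algebra homomorphism $U(\hat{\mathfrak n})^*\to U(\mathfrak n)^*$.

We claim that it agrees with $\phi$. The highest vector of the fundamental representation attached to $(i,a)$ generates the integrable representation of type $C$ with highest weight $\varpi_i$. Moreover, the Weyl group representative $\exp(-e_i)\exp(f_i)\exp(-e_i)$ acts as the product of the commuting representatives in the fibre over $i$. Hence each initial minor of $\hat{\mathbf i}$ restricts to the corresponding initial minor of $\mathbf i$. The claim follows from the Laurent phenomenon, since $U(\mathfrak n)^*$ is a domain.

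By Proposition 2 and (K3), there is consequently a finite-dimensional graded $\hat R$-module $M$ with
$$\sum_{\hat\nu\text{ lifting }\nu}\dim e(\hat\nu)M=u(e_\nu).\tag{5}$$

**Step 3: an action of $R$ on $M$.** This is a case of Webster's unfurling [Web]; we give the short proof. Let $\eta_k,\hat\psi_k$ be the dots and crossings of $\hat R$. Consider
$$\mathcal P=\bigoplus_{\hat\nu}\mathbb C[[\eta]]\,e(\hat\nu),\qquad \hat\nu=\big((\nu_1,a_1),\dots,(\nu_n,a_n)\big),$$
summed over all lifts of words of weight $\beta$. The corresponding blocks of $\hat R$, completed with respect to the grading, act on $\mathcal P$. This action is faithful, because it is faithful in each degree.

The substitution $\xi_k=a_k\exp(d_{\nu_k}\eta_k)$ identifies $\mathcal P$ with the sum of the completions of the polynomial representation of $R(\beta)$ at the points $(a_1,\dots,a_n)$. So $R(\beta)$ also acts on $\mathcal P$, by (2). The operator $\psi_ke(\hat\nu)$ is as follows.

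- If $\hat\nu_k=\hat\nu_{k+1}$, it is $\frac{\eta_k-\eta_{k+1}}{\xi_k-\xi_{k+1}}\hat\psi_k$, and the fraction is a power series.
- If $\nu_k=\nu_{k+1}$ but $a_k\ne a_{k+1}$, it is $(\xi_k-\xi_{k+1})^{-1}(\hat\psi_k-1)$. The denominator is a unit on both summands involved.
- If $\nu_k\ne\nu_{k+1}$, it is $\hat\psi_k$ times a unit.

For the last case, note that
$$Q_{ij}(ae^{d_i\eta},be^{d_j\eta'})=e^{-d_ic_{ij}\eta'}\,Q_{ij}(ae^{d_i(\eta-\eta')},b).$$
This is a unit times $\eta-\eta'$ if $(i,a)$ and $(j,b)$ are adjacent, and is a unit otherwise.

Thus $R(\beta)$ maps into the completion of $\hat R$, which acts on $M$. By (5), the resulting $R(\beta)$-module has the required dimensions. All eigenvalues of its dots are roots of unity.

**Step 4: arbitrary parameters.** Let $T$ be the scheme of parameters $Q$, which is of finite type over $\mathbb Z$. Let $Z\to T$ be the finite-type scheme of matrix representations of $R(\beta)$ with the prescribed dimensions and invertible dots. Its image is constructible. Since $T$ is Jacobson, surjectivity will follow if the image contains every closed point.

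A closed point gives parameters over some $\overline{\mathbb F}_p$. Using $\mathbb C\cong\overline{\mathbb Q}_p$, choose a valuation ring $\mathcal O$ with fraction field $\mathbb C$ and residue field $\overline{\mathbb F}_p$. In (4), lift $\kappa$ to a unit and each $\lambda_r$ to a root of unity. Multiplying these lifts by roots of unity of $p$-power order makes them distinct without changing their reductions. We obtain cyclotomic parameters defined over $\mathcal O$.

Take $M$ from Step 3, and consider the $R_{\mathcal O}(\beta)$-submodule generated by a basis. It is finitely generated over $\mathcal O$, because $R_{\mathcal O}(\beta)$ is finite over $\mathcal O[\xi]$ and each dot satisfies a monic polynomial over $\mathcal O$ on $M$. Being torsion-free, it is free. Its reduction has the prescribed dimensions and invertible dots.

Hence $Z\to T$ is surjective. Its fibre over any point of $T(\mathbf k)$ is nonempty, and so has a $\mathbf k$-point. ∎

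**Lemma 4.** *For $\mathbf k$ algebraically closed, there is a graded $R(\beta)[z]$-module $\mathsf M$, with $\deg z=2$, such that $\mathsf M$ is finite free over $\mathbf k[z]$, the dots act injectively, and $[\mathsf M/z\mathsf M]_1=u$.*

*Proof.* Put $\epsilon(\nu)=\sum_{j<k,\ \nu_j>\nu_k}(\alpha_{\nu_j},\alpha_{\nu_k})$. Checking generators shows that $e(\nu')Re(\nu)$ lives in degrees congruent to $\epsilon(\nu')-\epsilon(\nu)$ modulo $2$. For $M$ as in Proposition 3, form
$$\widetilde M=\bigoplus_\nu\ \bigoplus_{m\equiv\epsilon(\nu)\ (\mathrm{mod}\ 2)}e(\nu)M\,z^{m/2}.$$
Let a homogeneous $r\in R(\beta)$ act as $r\,z^{\deg(r)/2}$. Let $\mathsf M$ be the $R(\beta)[z]$-submodule generated by a homogeneous $\mathbf k[z^{\pm1}]$-basis of $\widetilde M$.

The grading of $R(\beta)$ is bounded below, hence so is that of $\mathsf M$. Therefore $\mathsf M$ is finite free over $\mathbf k[z]$, and $e(\nu)\mathsf M$ has rank $\dim e(\nu)M$. The dots are invertible on $\widetilde M$, so they are injective on $\mathsf M$. ∎

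## 5. Proofs of Theorems A and B

*Proof of Theorem A.* By absolute simplicity, we may assume that $\mathbf k$ is algebraically closed. Call a seed *monoidal* if all its quantum cluster monomials are simple classes up to powers of $v$. The initial seed is monoidal by (K2).

In a monoidal seed, the class of every simple $L\in\mathscr C_w$ has Laurent coefficients in $\mathbb A_+$. This is the argument of [HL]. For $m\gg0$, the element $X^m[L]$ is a combination of cluster monomials of that seed. It is also a power of $v$ times the class of a module. Its coefficients are therefore graded composition multiplicities, up to powers of $v$.

Suppose $t$ is monoidal. Let $U$ be a quantum cluster monomial of $t'=\mu_kt$ in which $X_k'$ has exponent $a$. After rescaling $U$ by a power of $v$, the exchange relation gives
$$U=X^h\,\Pi(Y_k)$$
in the seed $t$, where $\Pi\in\mathbb A[y]$ has degree $a$ and constant term $1$.

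By Lemma 4,
$$U|_{v=1}=\sum_Ln_L[L]_1$$
with finitely many simple modules $L$ and positive integers $n_L$. These modules lie in $\mathscr C_w$, by (K2) and linear independence of simple classes. Their Laurent expansions in $t$ are positive, so no cancellation occurs in this equation. Every exponent of $[L]$ is thus an exponent of $U$. Hence
$$[L]=X^hP_L(Y_k),\qquad P_L\in\mathbb A_+[y],\quad\deg P_L\le a.$$

Now work in the quantum torus of $t'$. It contains $U^{-1}$ and, by the Laurent phenomenon, $[L]$. We have
$$\Pi(Y_k)\cdot U^{-1}[L]=P_L(Y_k).$$
Since $Y_k$ is a nonconstant monomial of this torus, the torus is a free left $\mathbb A[Y_k^{\pm1}]$-module with a basis containing $1$. Therefore $\Pi$ divides $P_L$ in $\mathbb A[y^{\pm1}]$.

Comparing degrees gives $P_L=c_L\Pi$ with $0\ne c_L=P_L(0)\in\mathbb A_+$. Then $\sum_Ln_Lc_L(1)=1$. So exactly one $L$ occurs, and $c_L$ is a power of $v$. Thus $t'$ is monoidal, and by induction all seeds are.

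The resulting modules are real, because the square of a cluster monomial is a cluster monomial. Any factor of a cluster variable in $\mathcal A(\mathbf i)$ is a scalar times a Laurent monomial in a seed containing that variable. Its exponents are nonnegative: for mutable indices by Laurentness after mutation, and for frozen indices by polynomiality in the frozen variables. So cluster variables are irreducible, and their modules are prime. This proves (1).

By (1), the module $\mathsf M/z\mathsf M$ of Lemma 4 is simple, so $\mathsf M$ is an affinization. This proves (2).

Finally, the exchange relation shows that $M_k\circ M_k'$ and $M_k'\circ M_k$ have length two, with the stated composition factors. Now (3) follows from (K4). ∎

*Proof of Theorem B.* For reduced $\mathbf i$, we have just shown that every simple class, and hence every cluster variable of $A_q(\mathfrak n(w))$, is positive in every seed.

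By Tran [Tra, Theorem 5.3], every quantum cluster variable is a quantum $F$-polynomial in the $Y_k$, multiplied by a monomial and a power of $v$. This polynomial depends only on the principal part, the $\delta_k$, and the mutation sequence. Rescaling the $\delta_k$ on a connected component only replaces $q$ by a power of $q$. So positivity does not depend on the coefficients or the quantization. It is invariant under mutation by definition, and it passes to principal submatrices by freezing.

For an arbitrary word we insert separators, as in [Bi]. Adjoin a letter $0$ with $d_0=1$, $c_{i0}=-2$ and $c_{0i}=-2d_i$. The word $(i_1,0,i_2,0,\dots,0,i_l)$ admits no braid move and has no adjacent equal letters. It is therefore reduced, by Tits' solution of the word problem. Its exchange matrix restricts to $B^{\mathbf i}$ on the original positions.

Finally, number the indices of an acyclic matrix $B$ so that $b_{jk}\le0$ for $j<k$. Then $B$ is the principal part for the word $(1,\dots,n,1,\dots,n)$ in the Cartan matrix with off-diagonal entries $-|b_{jk}|$. ∎

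## 6. Symmetrizers with prime-power ratios

Fix a quantum seed whose $\delta_k$ all lie in $\mathcal D=\{\delta,\delta p,\delta p^2,\dots\}$, where $p$ is prime. For $n\in\mathbb Z^{J_{\rm ex}}$ and $m\in\mathbb R^J$, put
$$Y^n=X^{\tilde Bn},\qquad\langle n,m\rangle=\sum_k\delta_kn_km_k,\qquad\omega(n,n')=\langle n,\tilde Bn'\rangle.$$
Then $Y^nX^m=q^{\langle n,m\rangle}X^mY^n$ for integral $m$. We work with power series in the $Y^n$, $n\geq0$, filtered by the degree $|n|=\sum n_k$. Define
$$E_d^\pm(y)=\prod_{j\ge0}(1\pm q^{dj}y)^{\pm1}.$$

An *elementary factor* is a series $E=E_d^\pm(v^sY^n)$, where $0\ne n\ge0$, $s\in\mathbb Z$, $d\in\mathcal D$, and $d$ divides every $\delta_kn_k$. We call $n$ its exponent and $d$ its type. For $\varepsilon=-\operatorname{sgn}\langle n,m\rangle$, telescoping gives
$$E^\varepsilon X^mE^{-\varepsilon}=X^m\prod_{j=1}^{|\langle n,m\rangle|/d}(1\pm v^{s_j}Y^n)^{\pm1}\tag{6}$$
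for some integers $s_j$. This series has coefficients in $\mathbb A_+$. We shall show that all walls of the quantum scattering diagram are products of elementary factors.

### 6.1. Reordering elementary factors

The first lemma uses a unimodality argument due to Andrews and Haiman; compare [Hai, §2.5].

**Lemma 5.** *For a partition $\lambda$ of $a$ and $g=\gcd(a,r)$, the Schur polynomial $s_\lambda$ satisfies*
$$\frac{1-\theta^g}{1-\theta^r}\,s_\lambda(1,\theta,\dots,\theta^{r-1})\in\mathbb N[\theta].$$

*Proof.* Let $P(\theta)$ be the Schur specialization, which we may assume is nonzero. If $\zeta^r=1$, multiplication by $\zeta$ permutes the list $1,\zeta,\dots,\zeta^{r-1}$, so $P(\zeta)=\zeta^aP(\zeta)$. Hence $P(\zeta)=0$ unless $\zeta^g=1$. The displayed expression is therefore a polynomial.

Divide $P$ by its lowest power of $\theta$, and let $e$ be the resulting degree. As an $\mathfrak{sl}_2$-character, $P$ is symmetric and unimodal. So $(1-\theta^g)P$ has nonnegative coefficients in degrees at most $e/2$. The same holds after multiplying by $(1-\theta^r)^{-1}$. The quotient is palindromic of degree $e+g-r\le e$, so all its coefficients are nonnegative. ∎

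Fix a positive power $\rho$ of $q$. A *weighted space* is a finite-dimensional super vector space graded by powers of $v$. For such a space $V$, put
$$\mathsf S(V;y)=\sum_{a\geq0}\operatorname{ch}\operatorname{Sym}^a\big(V\otimes\mathbb Q[\gamma]\big)\,y^a .$$
Here $\gamma$ is even of weight $\rho$, symmetric powers are taken in the super sense, and $\operatorname{ch}$ sums weights without signs. If $\rho=q^d$, an odd line of weight $1$ gives $E_d^+(y)$, and an even line gives $E_d^-(y)$.

**Lemma 6.** *Suppose $y_1y_2=\rho^my_2y_1$ with $m\ge1$. There are weighted representations $\Omega_{a,b}$ of $\mathfrak S_a\times\mathfrak S_b$, each purely even or purely odd, such that for all weighted spaces $V_1,V_2$,*
$$\mathsf S(V_2;y_2)\,\mathsf S(V_1;y_1)=\prod_{b/a\text{ increasing}}\mathsf S(V_{a,b};y_2^by_1^a),$$
*where $V_{a,b}=\big(\Omega_{a,b}\otimes V_1^{\otimes a}\otimes V_2^{\otimes b}\big)_{\mathfrak S_a\times\mathfrak S_b}$.*

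*Proof.* For finite sets $S,T$, take the quiver with $m$ arrows from each element of $S$ to each element of $T$. Let $\mathfrak M_{S,T}$ be its stack of complex representations of dimension one at every vertex. Its rational cohomology is a polynomial ring with one generator for each vertex. Give $H^{2j}$ the weight $\rho^jy_2^{|T|}y_1^{|S|}$.

Define the slope to be $|T|/|S|$, and call a representation semistable if no nonzero subrepresentation has smaller slope. We use two theorems.

First, the Harder–Narasimhan stratification is equivariantly perfect, and all cohomology involved is even [Kir, Rei]. The strata are indexed by ordered set partitions $(S_r,T_r)_r$ of strictly increasing slope. Such a stratum has codimension $m\sum_{r<r'}|S_r||T_{r'}|$ and cohomology $\bigotimes_rH^*(\mathfrak M^{ss}_{S_r,T_r})$. Permutations of $S$ and $T$ preserve the stratification and the complex orientations. So the resulting decomposition holds as representations of $\mathfrak S_S\times\mathfrak S_T$. The shift by codimension matches our weights, since
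$$(y_2^by_1^a)(y_2^{b'}y_1^{a'})=\rho^{mab'}y_2^{b+b'}y_1^{a+a'}.\tag{7}$$

Second, the Euler form $\chi$ is symmetric on each slope. The PBW theorem of Davison and Meinhardt [DMe, Theorems A and C] therefore applies, with zero potential. It says that the perverse associated graded of the semistable cohomological Hall algebra of a fixed slope is free commutative, with sign rule $(-1)^{\chi(\cdot,\cdot)}$, on spaces $\Omega\otimes\mathbb Q[\gamma]$. Here $\Omega$ is the finite-dimensional BPS cohomology, which is the lowest step of the perverse filtration, and $\gamma$ is the first Chern class of the determinant line bundle.

The filtration, the product and $\gamma$ are preserved by relabelling vertices. Consequently, as a representation, $H^*(\mathfrak M^{ss}_{S,T})$ is the sum over unordered set partitions into blocks of the same slope of
$$\bigotimes_r\big(\Omega_{S_r,T_r}\otimes\mathbb Q[\gamma]\big).$$
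The degree shift of the Hall product again matches (7).

If $(a_0,b_0)$ is the primitive vector of this slope, exchanging blocks of sizes $j(a_0,b_0)$ and $j'(a_0,b_0)$ gives the sign $(-1)^{ma_0b_0jj'}$. This is the super sign rule if we give $\Omega_{ja_0,jb_0}$ the parity of $ma_0b_0j$.

Now tensor with $V_1^{\otimes a}\otimes V_2^{\otimes b}$, take coinvariants, and sum over $a,b$. This operation turns sums over ordered set partitions into tensor products, and sums over unordered set partitions into symmetric algebras. Applied to $H^*(\mathfrak M_{S,T})$, it gives the left side of the formula. The two decompositions give the right side. ∎

Consider exponents in a plane on which $\omega\ne0$. Call a product *ordered* if $\omega(n,n')\ge0$ whenever a factor with exponent $n$ stands to the left of one with exponent $n'$.

**Lemma 7.** *Modulo degree $>\ell$, every finite product of elementary factors with exponents in this plane equals an ordered product of elementary factors.*

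*Proof.* First consider $E_2E_1$, with exponents satisfying $\omega(n_1,n_2)>0$. Since $\mathcal D$ is totally ordered by divisibility, the two types are $d$ and $rd$, where $r$ is a power of $p$. Suppose $E_1$ has type $d$. In the other case, exchange the roles of $V_1$ and $V_2$ below.

Put $\theta=q^d$ and $\rho=\theta^r$. The type $rd$ of $E_2$ divides $\omega(n_1,n_2)$, so Lemma 6 applies to the arguments $y_1,y_2$ of the two factors. We have $E_i=\mathsf S(V_i;y_i)$, where $V_2$ is a line, and $V_1$ has pure parity and weights $1,\theta,\dots,\theta^{r-1}$.

The space $V_{a,b}$ has pure parity. For each weight of $\Omega_{a,b}$, the corresponding summand is a polynomial representation of $GL(V_1)$ of degree $a$. By Lemma 5,
$$\frac{\operatorname{ch}V_{a,b}}{1-\theta^r}=\frac{f}{1-\theta^g},\qquad f\in\mathbb A_+,\quad g=\gcd(a,r).$$
Therefore $\mathsf S(V_{a,b};y_2^by_1^a)$ is a finite product of series $E^\pm_{dg}(v^sY^{an_1+bn_2})$.

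These series are elementary. Indeed, $dg\in\mathcal D$ because $r$ is a power of $p$. Also $dg$ divides every $\delta_k(an_1+bn_2)_k$, because $g$ divides both $a$ and $r$. Thus
$$E_2E_1=E_1\cdot(\text{elementary factors of degree}\ge|n_1|+|n_2|)\cdot E_2 .$$

For a general product we sort, as in Nakanishi's classical ordering lemma [N1]. Discard factors of degree $>\ell$. Let $N_s$ count the wrongly ordered pairs, adjacent or not, whose degrees sum to $s$. Reordering an adjacent pair of total degree $s$ lowers $N_s$ by one and creates only pairs of larger total degree. So $(N_2,\dots,N_{2\ell})$ decreases lexicographically, and the process terminates. ∎

### 6.2. The scattering diagram

A wall is a codimension-one cone in a hyperplane $n^\perp\subset\mathbb R^J$, together with a series $f$ in $Y^n$. It is *incoming* if it contains $\tilde Bn$. Crossing from $\langle n,\cdot\rangle<0$ to $\langle n,\cdot\rangle>0$ contributes $f$, and the opposite crossing contributes $f^{-1}$. Later crossings multiply on the left, and products act by conjugation.

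By the Kontsevich–Soibelman theorem [GHKK, Theorem 1.21], there is a consistent diagram $\mathfrak D$, unique up to equivalence, whose incoming walls are
$$\big(e_k^\perp,\ E^+_{\delta_k}(v^{\delta_k}Y^{e_k})\big),\qquad k\in J_{\rm ex}.$$
For a generic point $x\in n^\perp$, write $f_x$ for the product of the series on the walls through $x$.

**Proposition 8.** *For every $\ell$, each $f_x$ is a product of elementary factors modulo degree $>\ell$.*

*Proof.* Induct on $\ell$, considering only hyperplanes whose normals have degree at most $\ell$. Let $x\in n_0^\perp$ be generic. Follow the ray $x+s\tilde Bn_0$, which lies in $n_0^\perp$, from $s=+\infty$ to $s=0$. For large $s$ it meets only incoming walls, so the assertion holds there.

The series can change only at a point $z$ where the ray crosses another hyperplane. By genericity, the normals of the hyperplanes through $z$ span a plane on which $\omega\ne0$. For primitive $n\geq0$ in this plane, let $f_n^\pm$ be the series at $z\pm\epsilon\tilde Bn$, with $\epsilon>0$ small. Consistency around $z$ says that
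$$\prod_{\text{reverse ordered}}f_n^+=\prod_{\text{ordered}}f_n^- .$$

Suppose the assertion holds for $f_{n_0}^+$. By induction on $\ell$, every other $f_n^+$ is a product of elementary factors and an error of degree $\ell$ in direction $n$. These errors are central modulo degree $>\ell$. Move them aside, apply Lemma 7, and return each error to its own direction. Ordered factorizations by direction are unique, so $f_{n_0}^-$ is a product of elementary factors. After finitely many crossings we reach $x$. ∎

### 6.3. Proof of Theorem C

A theta function $\vartheta_m$ is a sum over broken lines with initial monomial $X^m$ and a fixed generic endpoint. A segment carrying $cX^{m'}$ moves in direction $-m'$. At a wall, its monomial is replaced by a term of its image under wall-crossing. By [Man, Theorem 2.14 and Proposition 2.15]:

- changing the endpoint transforms $\vartheta_m$ by wall-crossing;
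- the structure constants are sums of products of two broken-line coefficients and a power of $v$.

The direction of travel gives exactly the sign $\varepsilon$ in (6). By Proposition 8, all broken-line coefficients lie in $\mathbb A_+$. This proves the assertions about theta functions. It remains to show that quantum cluster monomials are theta functions.

At $v=1$, conjugation by an elementary factor becomes
$$x^m\longmapsto x^m(1\pm y^n)^{\mp\langle n,m\rangle/d}.$$
By uniqueness, $\mathfrak D$ specializes to the classical cluster scattering diagram. No nontrivial $f_x$ disappears, since its lowest-degree contributions all have the same sign.

We use the following classical facts [GHKK, N1].

- The extended $g$-vectors $g_j$ of a seed $t$ span a chamber $\mathcal C_t$, with both signs allowed in frozen directions.
- The facet between $\mathcal C_t$ and $\mathcal C_{\mu_kt}$ has a primitive normal $c\geq0$, with $\langle c,g_k\rangle=\pm\delta_k$ and $\langle c,g_j\rangle=0$ for $j\ne k$. Its automorphism is $x^m\mapsto x^m(1+y^c)^{-\langle c,m\rangle/\delta_k}$.
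- If $m$ and the endpoint lie in $\mathcal C_t$, the classical theta function is $x^m$.

We determine the quantum series on such a facet. Its elementary factors of exponent $c$ have types $d$ dividing $\delta_k$, and the classical limit gives $\sum1/d=1/\delta_k$. So there is exactly one, of type $\delta_k$. Comparing the coefficients of $y^{2c}$ in the logarithm shows that it is $E^+$. The remaining factors have trivial classical limit, so there are none. The series is thus $E^+_{\delta_k}(v^sY^c)$.

The bar anti-involution, followed by inversion, fixes the incoming walls. By uniqueness it fixes every $f_x$, which forces $s=\delta_k$.

Let $g_k'$ be the new $g$-vector of $\mu_kt$. Crossing from $\mathcal C_{\mu_kt}$ to $\mathcal C_t$ now fixes $X^{g_j}$ for $j\ne k$, and sends
$$X^{g_k'}\longmapsto X^{g_k'}+X^{g_k'+\tilde Bc}.$$
As in the classical theory, these two exponents are $-g_k+\sum_j[\pm b_{jk}^{\,t}]_+g_j$, where $(b^{\,t}_{jk})$ is the exchange matrix of $t$. This is the quantum exchange relation. By induction on mutations, transport from $\mathcal C_t$ to the initial chamber sends $X^{\sum_ja_jg_j}$ to the quantum cluster monomial of $t$ with exponent vector $a$.

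For $m=\sum_ja_jg_j$ and an endpoint in $\mathcal C_t$, the classical theta function is a single monomial. Positivity of broken lines then gives $\vartheta_m=X^m$ at that endpoint. Transporting to the initial chamber identifies $\vartheta_m$ with the quantum cluster monomial, which therefore has coefficients in $\mathbb A_+$.

Mutation preserves the $\delta_k$, so any seed can be taken as the initial one. Other quantizations of $B$ are covered by Tran's theorem, as in the proof of Theorem B. ∎
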